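\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\perf}{\mathsf{perf}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[Jacobians of quaternionic surfaces]{Jacobians of quaternionic surfaces\\ and of rational varieties}
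\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Schottky problem for quaternionic surfaces: we determine which principally polarized tori arise from Azumaya algebras of rank four on smooth projective complex surfaces. It follows that every principally polarized abelian variety is a direct factor of the intermediate Jacobian of a threefold, and of a rational variety of any odd dimension $\geq 5$. We also prove that (i) the primitive integral Hodge structure of a general cubic of any dimension $n\geq 5$ embeds isometrically in the cohomology of a rational $n$-fold, and (ii) the Jacobian of a general cubic fivefold is exactly the Jacobian of a rational fivefold.
\end{abstract}

\maketitle

\section{Introduction}
\subsection*{Jacobians}
Let $Y$ be a smooth projective complex variety of dimension $n$. We write $\sH(Y)$ for the lattice $H^n(Y,\bbZ)/\tors$, endowed with its Hodge structure and its intersection form. A bar denotes the change of sign of the form, and Tate twists are omitted throughout.

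A {\em principal torus} is a polarizable Hodge lattice $\Lambda$ of type $(1,0)+(0,1)$ together with a unimodular alternating form $\psi$ which is a morphism of Hodge structures. We do not ask $\psi$ to be definite. Products of principal tori are orthogonal sums. A principally polarized abelian variety $(A,\Theta)$ of dimension $g$ is regarded as the principal torus $H^1(A,\bbZ)$, with the form given by the {\em minimal class} $\Theta^{g-1}/(g-1)!$. We say that $Y$ has {\em level one} if $n=2m+1$ and only the types $(m+1,m)$ and $(m,m+1)$ occur in $\sH(Y)$. In this case $\sH(Y)$ is a principal torus, the {\em intermediate Jacobian} $J(Y)$.

Clemens and Griffiths \cite{CG} showed that the Jacobian of a rational threefold is a direct factor of a product of Jacobians of curves. This obstructs rationality because the Schottky problem is not vacuous: most principally polarized abelian varieties are not such factors. The same argument shows that if $Y$ is a rational $n$-fold, then $\sH(Y)$ is a direct factor of the middle cohomology of an iterated blow-up of $\bbP^n$. The natural next test case is the cubic fivefold, which also has level one \cite{Deligne}.

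Marcolli and Tabuada \cite{MT} attached to every noncommutative Chow motive $N$ an abelian variety ${\bf J}(N)$, defined up to isogeny. Bernardara and Tabuada \cite{BT} then used this functor to relate semi-orthogonal decompositions to principal polarizations, and thereby to the Clemens--Griffiths criterion.

\subsection*{Motivating question}
A Jacobian can only obstruct rationality if some tori are excluded as Jacobians of the possible centers of blow-up. So one would like to know the following.

\vspace{0.2cm}

{\it Question: Which principal tori arise from noncommutative surfaces, and is any restriction left that could obstruct rationality beyond dimension three?}

\subsection*{Statement of results}
A {\em quaternionic surface} $(S,\cA)$ is a smooth projective surface with an Azumaya algebra of rank four. Equivalently, it is a smooth conic bundle $\pi:Z\to S$, the Severi--Brauer scheme of $\cA$. By \cite{TVdB} and \cite{MT}, the isogeny class ${\bf J}(\perf(S,\cA))$ is that of $\mathrm{Pic}^0(S)\times\mathrm{Alb}(S)$, whatever $\cA$ is. The threefold $Z$ has level one, and $J(S,\cA):=J(Z)$ is a principal torus in this isogeny class. It does depend on $\cA$, and our first theorem lists its possible values.

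\begin{theorem}\label{thm:main}
\begin{itemize}
\item[(i)] A principal torus $(\Lambda,\psi)$ is isomorphic to $J(S,\cA)$ for some quaternionic surface if and only if the Hodge lattice $\Lambda$ has an involution $\iota$ such that
\begin{equation}\label{eq:involution}
\psi(\iota x,\iota y)=-\psi(x,y)\quad\text{and}\quad\psi(x,\iota x)\in 2\bbZ\qquad\text{for all }x,y\in\Lambda\,.
\end{equation}
\item[(ii)] For every principal torus $T$, there is a quaternionic surface with $J(S,\cA)\simeq T\times\overline{T}$. In particular, every principally polarized abelian variety is a direct factor of the Jacobian of a smooth projective threefold with $h^{3,0}=0$.
\item[(iii)] If a very general principally polarized abelian variety of dimension $\geq4$ is a direct factor of $J(S,\cA)$, then the Brauer class of $\cA$ is non-trivial.
\end{itemize}
\end{theorem}

Item (iii) says that noncommutativity cannot be removed from item (ii). The consequence for rational varieties is the following.

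\begin{corollary}\label{cor:main}
Let $n\geq5$ be odd. Every principal torus is a direct factor of $J(R)$ for some smooth projective rational $n$-fold $R$ of level one.
\end{corollary}

So in odd dimension $\geq5$ the direct factor criterion excludes no variety of level one. It is well known that the {\em proof} of Clemens and Griffiths breaks down in higher dimension, because the centers of blow-up are no longer curves; see for example the introduction of \cite{CKK}. Corollary~\ref{cor:main} shows that no better knowledge of these centers can repair it.

The closest earlier results that we know of multiply the polarization by an integer. By Welters \cite{Welters}, every $(A,\Theta)$ lies in the Jacobian of a curve with induced polarization $2^{g-1}(g-1)!\,\Theta$. By Engel, de Gaay Fortman and Schreieder \cite{EGS}, no curve gives an odd multiple of $\Theta$ when $A$ is very general and $g\geq4$. We reach the multiple $1$ by representing the minimal class by a topological cycle on a surface and turning this cycle into an Azumaya algebra. The main external input is de Jong's period-index theorem \cite{deJong}. The resulting twist of the Hodge structure is an odd-degree analogue of the $B$-field twist of Huybrechts and Stellari \cite{HS}.

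Our second theorem concerns cubics, in all dimensions $\geq 5$ and so in arbitrarily high level.

\begin{theorem}\label{thm:main2}
Let $X$ be a general cubic hypersurface of dimension $n\geq5$.
\begin{itemize}
\item[(i)] There exist a smooth projective $(n-2)$-fold $W$, a smooth projective rational $n$-fold $R$, and isometric embeddings of integral Hodge structures
$$H^n_\prim(X,\bbZ)\hookrightarrow\overline{\sH(W)}\hookrightarrow\sH(R)\,.$$
When $n$ is odd, their images are orthogonal direct summands.
\item[(ii)] When $n=5$, both embeddings can be taken to be isomorphisms. Thus $J(X)\simeq J(R)$ as principally polarized abelian varieties. Moreover, all the rational cohomology of $R$ outside degree $5$ is algebraic.
\end{itemize}
\end{theorem}

For $n=3$, item (i) is false by \cite{CG}. For $n=4$, it is the question raised in Hassett's survey \cite{Hassett}, which underlies Kulikov's approach to irrationality \cite{Kulikov}. Our variety $W$ resolves the discriminant double cover of the projection from a plane. This construction is classical. Voisin \cite{VoisinTorelli} used it for the special cubic fourfolds that contain a plane, Beauville \cite{Beauville} and O'Grady \cite{OGrady} treated quadric bundles over $\bbP^2$, and for $n=5$ the discriminant is one of the nodal symmetric determinantal surfaces of Catanese \cite{Catanese}. In high dimension the double cover has complicated singularities. We avoid computing with them by testing integrality on a single vanishing cycle.

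These results have definite limits. They do not decide whether any cubic is rational, and they leave the case $n=4$ of item (i) open. Except for the general cubic fivefold, they do not exclude finer Hodge-theoretic invariants, such as the class of $\sH(Y)$ in a Witt group. They say nothing about obstructions from quantum cohomology \cite{KKPY,CKK}. Finally, we do not construct integral Jacobians for arbitrary smooth and proper dg categories, which is the subject of Blanc's lattice conjecture \cite{Blanc}.

\section{Preliminaries}
All varieties are defined over $\bbC$, and cohomology has rational coefficients unless stated otherwise. We will use repeatedly that a unimodular sub-Hodge lattice is an orthogonal direct summand.

\subsection{Rational varieties}\label{sub:rational}
Let $W$ be a smooth projective variety of dimension $d$. Choose a smooth projective rational variety $Y$ of dimension $d+1$ and a hypersurface $W_0\subset Y$ birational to $W$. A generic projection to $\bbP^{d+1}$ will do. By Hironaka's theorem, there is a sequence of smooth blow-ups $Y'\to Y$ such that the strict transform $W'$ of $W_0$ is smooth and $W'\dashrightarrow W$ is a morphism. Let $R$ be the blow-up of $Y'\times\bbP^1$ along $W'\times\{0\}$. It is a smooth projective rational variety of dimension $d+2$.

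\begin{lemma}\label{lem:rational}
There is an orthogonal decomposition $\sH(R)=\sH(Y'\times\bbP^1)\oplus\overline{\sH(W')}$, and $\overline{\sH(W)}$ is an orthogonal direct summand of $\sH(R)$. If $d=3$ and $h^{3,0}(W)=0$, then $R$ has level one.
\end{lemma}
\begin{proof}
The decomposition is the blow-up formula. The sign appears because the exceptional divisor has degree $-1$ on its fibers. Since $W'\to W$ has degree one, pull-back embeds the unimodular lattice $\sH(W)$ isometrically in $\sH(W')$.

If $d=3$, then $H^5(Y'\times\bbP^1)=H^3(Y')\oplus H^5(Y')$, and these two summands are dual to each other. The last claim follows from $h^{3,0}(Y')=0$ and $h^{3,0}(W')=h^{3,0}(W)$.
\end{proof}

\subsection{Interior cohomology}\label{sub:interior}
For a smooth variety $V$, let $H^j_!(V)$ be the image of $H^j_c(V)\to H^j(V)$. Let $d=\dim V$, let $V\subset Y$ be a smooth projective compactification, and let $I\subset H^d(Y)$ be the image of $H^d_c(V)$. By Poincar\'e duality, the kernel of $H^d(Y)\to H^d(V)$ is $I^\perp$. Hence
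\begin{equation}\label{eq:interior}
H^d_!(V)=I/(I\cap I^\perp)\,,
\end{equation}
compatibly with Hodge structures and intersection forms.

\section{A key twist}\label{sec:twist}
Let $(S,\cA)$ be a quaternionic surface with conic bundle $\pi:Z\to S$. We omit $\pi^\ast$ from the notation, and put $\eta:=\frac12c_1(T_{Z/S})$. This is a rational class of type $(1,1)$ and of degree one on the fibers.

The structure group $\mathrm{PGL}_2(\bbC)$ reduces topologically to $\mathrm{SO}(3)$. So $Z$ is the sphere bundle of an oriented real vector bundle $N$ of rank three, and $\pi^\ast N\simeq T_{Z/S}\oplus\mathbb{R}$. Consequently
\begin{equation}\label{eq:classes}
c_1(T_{Z/S})^2=p_1(N)\quad\text{and}\quad c_1(T_{Z/S})\equiv w_2(N)\pmod 2\,.
\end{equation}
Here $w_2(N)\in H^2(S,\mu_2)$ is the obstruction to lifting the structure group to $\mathrm{SL}_2$. The Leray--Hirsch theorem and the first identity in \eqref{eq:classes} give a decomposition of Hodge structures, and a formula for the intersection form:
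\begin{equation}\label{eq:rational}
H^3(Z)=\eta H^1(S)\oplus H^3(S)\,,\qquad\langle\eta a+y,\eta a'+y'\rangle=\int_S(ay'+ya')\,.
\end{equation}
None of this depends on $\cA$. Only the position of the integral lattice does, and we now show that it can be prescribed.

\begin{lemma}\label{lem:deJong}
Let $S$ be a smooth projective surface. Every class in $H^2(S,\mu_2)$ is the obstruction class $w_2(N)$ of a smooth conic bundle over $S$.
\end{lemma}
\begin{proof}
We use twisted sheaves on the $\mu_2$-gerbe defined by the given class. De Jong's theorem \cite{deJong} states that over the function field of a complex surface the index of a Brauer class equals its order. So there is a twisted sheaf of rank two at the generic point. Extend it to a coherent twisted sheaf, and let $E$ be the reflexive hull. Since $S$ is a smooth surface, $E$ is locally free. Its determinant is an untwisted line bundle $L$.

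We correct the determinant by an elementary transformation, as in \cite{deJong}. Choose an ample divisor $H$ such that $|L+2H|$ contains a smooth curve $C$. Since $\mathrm{Br}(C)=0$, the restriction $E|_C$ is the tensor product of a twisted line bundle with an ordinary vector bundle. It therefore has an invertible quotient. The kernel $E'$ of the map from $E$ onto this quotient is locally free, with determinant $L(-C)\simeq\cO_S(-2H)$. Hence $E'(H)$ has trivial determinant. This identifies our gerbe with the gerbe of $\mathrm{SL}_2$-liftings of the conic bundle $\bbP(E')$.
\end{proof}

\begin{proposition}\label{prop:twist}
Let $S$ be a smooth projective surface and $w\in H^2(S,\bbZ)$ any class, not necessarily of type $(1,1)$. There is a quaternionic surface $(S,\cA)$ such that, in the decomposition \eqref{eq:rational},
$$J(S,\cA)=\big(\eta+\tfrac{w}{2}\big)H^1(S,\bbZ)\;\oplus\;H^3(S,\bbZ)/\tors\,.$$
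\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:deJong} to $w$ modulo $2$. By \eqref{eq:classes}, we have $c_1(T_{Z/S})+w=2\xi$ for some $\xi\in H^2(Z,\bbZ)$. This class has degree one on the fibers. So the integral Leray--Hirsch theorem gives $H^3(Z,\bbZ)=\xi H^1(S,\bbZ)\oplus H^3(S,\bbZ)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
{\bf Item (i)} We first show that the condition is necessary. Let $\tau$ be the fiberwise antipodal map of the sphere bundle $Z\to S$, and put $\iota:=\tau^\ast$. The map $\tau$ reverses the orientation of the fibers, so $\iota(\eta a+y)=-\eta a+y$. By \eqref{eq:rational}, $\iota$ preserves the Hodge structure and changes the sign of the form.

Let $x\in H^3(Z,\bbZ)$. Since $\tau$ has no fixed points, $Z\to Z/\tau$ is a double covering, and $x\cup\tau^\ast x$ is congruent modulo $2$ to a class pulled back from $Z/\tau$, namely the multiplicative transfer of $x$. The pull-back of a top degree class along a double covering vanishes modulo $2$. Hence $\langle x,\iota x\rangle$ is even.

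Conversely, let $\iota$ satisfy \eqref{eq:involution}. The eigenspaces $V^+$ and $V^-$ of $\iota$ in $\Lambda_\bbQ$ are isotropic sub-Hodge structures, so both are Lagrangian. Put $L:=\Lambda\cap V^+$ and $M:=\Lambda/L$. The projection $V^-\to M_\bbQ$ is an isomorphism of Hodge structures. As $\psi$ is unimodular, it induces a perfect pairing $M\times L\to\bbZ$.

Choose a section $s:M\to\Lambda$ of abelian groups, and consider the bilinear form
$$b(a,a'):=\psi\big(sa,(1+\iota)sa'\big)\,,\qquad a,a'\in M\,.$$
The number $b(a,a)=\psi(sa,\iota sa)$ is even for every $a$. Hence $b$ is congruent modulo $2$ to an alternating form. Replacing $s$ by $s+u$, with $u:M\to L$, adds $2\psi(sa,ua')$ to $b(a,a')$, and every bilinear form with even values arises in this way. So we may choose $s$ such that $b$ is alternating.

Let $A$ be the abelian variety with $H^1(A,\bbZ)=M$. Then $b$ is an element of $\mathrm{Hom}(\wedge^2M,\bbZ)=H_2(A,\bbZ)$. Let $S\subset A\times\bbP^2$ be a smooth surface which is a complete intersection of very ample divisors. By the Lefschetz hyperplane theorem, $H^1(S,\bbZ)=M$ and $H_2(S,\bbZ)\to H_2(A,\bbZ)$ is surjective. Hence there is a class $w\in H^2(S,\bbZ)$ with
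\begin{equation}\label{eq:w}
\int_Saa'w=b(a,a')\qquad\text{for all }a,a'\in M\,.
\end{equation}
Let $\cA$ be given by Proposition~\ref{prop:twist}.

Define $\Phi:\Lambda_\bbQ\to H^3(Z)$ as follows. If $x\in V^-$ has image $a\in M_\bbQ$, then $\Phi(x):=\eta a$. If $l\in V^+$, then $\Phi(l)\in H^3(S)$ is the class determined by
$$\int_Sa\,\Phi(l)=\psi(sa,l)\qquad\text{for all }a\in M\,.$$
Both $V^+$ and $H^3(S)$ are dual to $M_\bbQ$ as Hodge structures, so $\Phi$ is an isomorphism of Hodge structures. By \eqref{eq:rational} it is an isometry.

It remains to compare the lattices. Poincar\'e duality gives $\Phi(L)=H^3(S,\bbZ)/\tors$. The component of $sa'$ in $V^+$ is $l=\frac12(1+\iota)sa'$, and $\psi(sa,l)=\frac12b(a,a')$. By \eqref{eq:w} this means $\Phi(l)=\frac12a'w$. Therefore
$$\Phi(sa')=\big(\eta+\tfrac w2\big)a'\,.$$
Since $\Lambda=s(M)\oplus L$, Proposition~\ref{prop:twist} shows that $\Phi(\Lambda)=J(S,\cA)$.

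\vspace{0.1cm}

{\bf Item (ii)} Let $T=(\Lambda,\psi)$, and let $\iota$ exchange the two factors of $T\times\overline T$. It changes the sign of the form. The pairing of $(x,y)$ with $(y,x)$ is $\psi(x,y)-\psi(y,x)=2\psi(x,y)$. So item (i) applies.

\vspace{0.1cm}

{\bf Item (iii)} Let $(A,\Theta)$ be very general of dimension $\geq4$, and let $\theta$ be its minimal class, viewed as a form on $H^1(A,\bbZ)$. We have $\mathrm{End}(A)=\bbZ$. By the main theorem of \cite{EGS}, the class of every algebraic curve on $A$ is an even multiple of $\theta$.

Suppose that the Brauer class is trivial. Then $Z$ is the projectivization of an algebraic vector bundle, so it has a divisor class $\xi$ of degree one on the fibers. An isometric embedding of $H^1(A,\bbZ)$ in $J(Z)$ has the form $a\mapsto\xi f(a)+y(a)$, where $f$ and $y$ are morphisms of integral Hodge structures to $H^1(S,\bbZ)$ and $H^3(S,\bbZ)/\tors$. The map $f$ is induced by a morphism $u:S\to A$. The integral bilinear form $\int_Sf(a)y(a')$ is a morphism of Hodge structures, so it equals $k\theta$ for some $k\in\bbZ$. Expanding the intersection form gives
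$$\theta(a,a')=\int_Sf(a)f(a')\,\pi_\ast(\xi^2)+2k\,\theta(a,a')\,.$$
Thus $(1-2k)\theta$ is the class of the algebraic $1$-cycle $u_\ast\pi_\ast(\xi^2)$. This is a contradiction, and Theorem~\ref{thm:main} is proved.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $Z$ with $J(Z)\simeq T\times\overline T$. Lemma~\ref{lem:rational}, applied to $W=Z$, gives a rational fivefold $R$ of level one with $T$ a direct factor of $J(R)$. For $n=5+2k$ with $k\geq1$, the middle cohomology of $R\times\bbP^{2k}$ is the orthogonal sum of $H^5(R)$ and $H^3(R)\oplus H^7(R)$. It has level one because $h^{3,0}(R)=0$.
\end{proof}

\begin{remark}
For $T=(A,\Theta)$ in item (ii), the section $s(a)=(a,0)$ gives $b=\theta$. So $w$ is a topological $2$-cycle on $S$ representing the minimal class of $A$, and the Brauer class of $\cA$ is the one defined by $w/2$.
\end{remark}

\section{Quadric bundles}\label{sec:quadrics}
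This section prepares the proof of Theorem~\ref{thm:main2}. Fix $n\geq5$ and the plane $\Pi=\{y=0\}$ in $\bbP^{n+1}$, with coordinates $x_1,x_2,x_3,y_1,\ldots,y_{n-1}$. Put $B:=\bbP^{n-2}$. A cubic $X$ containing $\Pi$ has an equation
$$F=\sum_{i,j}\ell_{ij}(y)x_ix_j+2\sum_iq_i(y)x_i+c(y)\,,\qquad\text{with matrix}\quad Q_F=\begin{pmatrix}\ell&q\\ q^t&c\end{pmatrix}.$$
The matrices $Q_F$ are all the sections of the globally generated bundle $\mathrm{Sym}^2(\cE^\vee)(1)$, where $\cE=\cO_B^3\oplus\cO_B(-1)$. When $X$ is smooth along $\Pi$, the blow-up $\widetilde X$ of $X$ along $\Pi$ is the quadric bundle $f:\widetilde X\to B$ defined by $Q_F$.

\subsection*{Transverse cubics}
Let $\cQ$ be the quotient stack of the space of symmetric $4\times4$ matrices by $\mathrm{GL}_4\times\mathbb{G}_m$. The orbits are the strata of constant rank. We call $F$ {\em transverse at} $y\in B$ if $Q_F$ is transverse at $y$ to the stratum containing $Q_F(y)$. Equivalently, the map $B\to\cQ$ is smooth at $y$. In that case the quadric bundle is a smooth variety along $f^{-1}(y)$.

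Let $\cS$ be the Zariski open set of those $F$ which define a smooth cubic and are transverse everywhere. It is not empty. Indeed, a general $F$ is transverse by global generation. It is also smooth along $\Pi$, because $n-1\geq4$ general conics have no common zero.

The variety $\{z^2=\det Q\}$ is smooth over the matrices of rank $\geq3$. Fix an equivariant resolution of it, by blow-ups with centers over the matrices of rank $\leq2$. For $F\in\cS$, let $W$ be its pull-back along $B\to\cQ$. This is a smooth projective $(n-2)$-fold, birational to the double cover of $B$ branched along the sextic $D:=\{\det Q_F=0\}$. When $n=5$, only the ranks $\geq2$ occur and the double cover has finitely many ordinary double points. In that case we let $W$ be the blow-up of these points.

Write $U$, $D_1$, $D_2\subset B$ for the loci where the rank is $4$, $3$ and $\leq2$ respectively. Let $X_U\subset\widetilde X$ and $W_U\subset W$ be the preimages of $U$. The morphism $B\times\cS\to\cQ\times\cS$ is smooth. So, by the implicit function theorem, all these spaces are products with $\cS$, analytically locally on $B\times\cS$. Their cohomology groups, with or without compact supports, therefore form local systems on $\cS$.

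\begin{lemma}\label{lem:monodromy}
The image of $\pi_1(\cS)$ in $\mathrm{Aut}\,H^n(X,\bbZ)$ is the monodromy group of the family of all smooth cubics. A general cubic is isomorphic to a member of $\cS$.
\end{lemma}
\begin{proof}
By \cite[Thm.~2.1]{DM}, the scheme of planes in a general cubic of dimension $n\geq5$ is non-empty, smooth and connected. Let $\cU$ be the space of smooth cubic forms, and consider the map $\mathrm{GL}_{n+2}\times\cS\to\cU$, $(g,F)\mapsto F\circ g$. It is dominant. Its general fiber is open in a bundle over the scheme of planes whose fiber is a connected parabolic group, so it is irreducible. Hence the map is surjective on fundamental groups. Loops in $\mathrm{GL}_{n+2}$ act trivially on cohomology, and the lemma follows.
\end{proof}

\subsection*{Intersection pairings}
Let $\sigma$ be the involution of the \'etale double cover $W_U\to U$.

\begin{proposition}\label{prop:pairing}
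There is an isomorphism $H^{n-2}_!(W_U)\simeq H^n_!(X_U)$ of variations of Hodge structure on $\cS$, which multiplies the intersection form by $-1$.
\end{proposition}
\begin{proof}
The cover $W_U$ parametrizes the rulings of the smooth fibers of $f$. Hence $V:=X_U\times_UW_U$ is the fiber product over $W_U$ of two smooth conic bundles $C_1$ and $C_2$, which are exchanged by $\sigma$. Put
$$\delta:=\tfrac12\big(c_1(T_{C_1/W_U})-c_1(T_{C_2/W_U})\big)\in H^2(V)\,.$$
This class is algebraic and satisfies $\sigma^\ast\delta=-\delta$. On each fiber it is the difference of the two rulings, so its square has degree $-2$.

Let $h$ be the hyperplane class of $X$. Apply the Leray--Hirsch theorem to $V\to W_U$ and the classes $1,h,h^2,\delta$, and take $\sigma$-invariants. This gives
$$H^n(X_U)=\bigoplus_{i=0}^2h^iH^{n-2i}(U)\;\oplus\;\delta H^{n-2}(W_U)^-\,,$$
where the superscript denotes the anti-invariant part. There is a compatible decomposition with compact supports.

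The map $H^j_c(U)\to H^j(U)$ factors through $H^j(B)$, and the hyperplane class of $B$ vanishes on $U=B\setminus D$. So $H^j_!(U)=0$ for $j>0$. It follows that $H^{n-2}_!(W_U)$ is anti-invariant, and that $x\mapsto\delta x$ maps it isomorphically onto $H^n_!(X_U)$. Finally, for anti-invariant classes $x,x'$ with compact support,
$$\int_{X_U}\delta x\cdot\delta x'=\frac12\int_V\delta^2xx'=-\int_{W_U}xx'\,.$$
\end{proof}

\subsection*{A nodal degeneration}
\begin{lemma}\label{lem:loop}
There is an element $\gamma\in\pi_1(\cS)$ with the following properties.
\begin{itemize}
\item[(a)] It acts on $H^n(X)$ by $x\mapsto x\pm\langle x,v\rangle v$, where $v\in H^n_\prim(X,\bbZ)$ is the vanishing cycle of a one-nodal cubic.
\item[(b)] It acts on $H^{n-2}(W)$ by $x\mapsto x\pm\langle x,v'\rangle v'$, where $v'$ is an integral class.
\item[(c)] It acts trivially on $H^\ast(f^{-1}(D_2))$, and on $H^j_c(D_1)$ for $j\neq n-3$.
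\end{itemize}
\end{lemma}
\begin{proof}
Fix $y_0\in B$, and let $p$ be the point $x=0$, $y=y_0$. Let $F_0$ be general among the cubics which contain $\Pi$ and are singular at $p$. The latter condition says that $q(y_0)=0$ and that $c$ is singular at $y_0$. These cubics generate $\mathrm{Sym}^2(\cE^\vee)(1)$ away from $y_0$, so $F_0$ is transverse there. As before it is smooth along $\Pi$.

The matrix $\ell(y_0)$ is invertible, so $Q_{F_0}(y_0)$ has rank three. For $F$ near $F_0$ and $y$ near $y_0$, put $g:=c-q^t\ell^{-1}q$ and $x':=x+\ell^{-1}q$. The varieties $X$, $W$ and $D$ have the local equations
$$x'^t\ell x'+g=0\,,\qquad z^2=\det(\ell)\,g\,,\qquad g=0\,.$$
The quadratic part of $c$ at $y_0$ is general. So for $F=F_0$ the function $g$ has a non-degenerate critical point at $y_0$, with critical value $0$.

Choose $F_1\in\cS$ with $F_1(p)\neq0$, and put $F_t:=F_0+tF_1$. Then $F_t\in\cS$ for small $t\neq0$, and $\partial g/\partial t=F_1(p)\neq0$ at $(y_0,0)$. Hence each of the families $X_t$, $W_t$ and $D_t$ has a Lefschetz critical point over $(y_0,0)$. Away from $(y_0,0)$ all our families are locally products, by transversality.

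Let $\gamma$ be a small loop around $t=0$. Properties (a) and (b) are the Picard--Lefschetz formula. The family $f^{-1}(D_2)$ does not meet the fiber over $(y_0,0)$, so it has no vanishing cycles. The vanishing cycles of the constant sheaf on $D_1$, extended by zero to $D$, are supported at $y_0$ and lie in degree $\dim D=n-3$. This proves (c).
\end{proof}

\section{Proof of Theorem~\ref{thm:main2}}
{\bf Item (i)} By Lemma~\ref{lem:monodromy} we may assume that $X$ belongs to $\cS$. Put $P:=H^n_\prim(X)$. We use two classical facts of Lefschetz theory \cite[Chapters~2--3]{VoisinBook}. The monodromy group of smooth cubics acts irreducibly on $P$, and the orbit of one vanishing cycle generates the lattice $H^n_\prim(X,\bbZ)$. By Lemma~\ref{lem:monodromy}, both facts hold for $\pi_1(\cS)$. In particular the element $\gamma$ of Lemma~\ref{lem:loop} acts non-trivially on $P$.

We regard $P$ as a subspace of $H^n(\widetilde X)$, and first show that it restricts to zero on $f^{-1}(D)$. There is an exact sequence of representations of $\pi_1(\cS)$
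$$H^n_c(f^{-1}(D_1))\longrightarrow H^n(f^{-1}(D))\longrightarrow H^n(f^{-1}(D_2))\,.$$
The fibers over $D_1$ are quadric cones, whose rational cohomology has the basis $1,h,h^2$. So the first term is $H^n_c(D_1)\oplus H^{n-2}_c(D_1)\oplus H^{n-4}_c(D_1)$. By Lemma~\ref{lem:loop}(c), $\gamma$ acts trivially on both outer terms. Hence the irreducible representation $P$ is not a constituent of the middle term, and the restriction vanishes.

It follows that $P$ lies in the image of $H^n_c(X_U)$. Since the form on $P$ is non-degenerate, \eqref{eq:interior} gives an isometric embedding $P\hookrightarrow H^n_!(X_U)$. By Proposition~\ref{prop:pairing} and \eqref{eq:interior}, we obtain an embedding
$$P\hookrightarrow H^{n-2}_!(W_U)=I/(I\cap I^\perp)\,,$$
where $I\subset H^{n-2}(W)$ is the image of $H^{n-2}_c(W_U)$. Polarizable variations of rational Hodge structure on $\cS$ form a semi-simple category, so this embedding lifts to $I$. The result is a morphism of variations
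\begin{equation}\label{eq:phi}
\phi:P\longrightarrow H^{n-2}(W)\qquad\text{with}\qquad\langle\phi x,\phi x'\rangle=-\langle x,x'\rangle\,.
\end{equation}

We now show that $\phi$ is integral. It commutes with $\gamma$, so Lemma~\ref{lem:loop} gives
$$\langle x,v\rangle\,\phi(v)=\pm\langle\phi x,v'\rangle\,v'\qquad\text{for all }x\in P\,.$$
Choose $x$ with $\langle x,v\rangle\neq0$. Then $\phi(v)=\lambda v'$ for some $\lambda\in\bbQ^\times$, and \eqref{eq:phi} gives $\langle\phi x,v'\rangle=-\lambda^{-1}\langle x,v\rangle$. Substituting, we find $\lambda^2=\pm1$, so $\lambda=\pm1$. Thus $\phi(v)$ is integral. By equivariance, $\phi$ maps the whole orbit of $v$ into $\sH(W)$, and this orbit generates $H^n_\prim(X,\bbZ)$.

This gives the first embedding, and Lemma~\ref{lem:rational} gives the second. When $n$ is odd, $H^n_\prim(X,\bbZ)=H^n(X,\bbZ)$ is unimodular, so its image is an orthogonal direct summand.

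\vspace{0.1cm}

{\bf Item (ii)} Let $n=5$. The complement of $W_U$ in $W$ consists of the exceptional quadrics and of the minimal resolution of the nodal sextic surface $D$. All these surfaces have $b_1=0$. The kernel of $H^3(W)\to H^3(W_U)$ is the Gysin image of their first cohomology groups \cite[Cor.~8.2.8]{HodgeIII}, so it is zero. By \eqref{eq:interior} and Proposition~\ref{prop:pairing},
$$b_3(W)=\dim H^3_!(W_U)=\dim H^5_!(X_U)\leq b_5(\widetilde X)=b_5(X)\,.$$
So the unimodular lattice $\phi(H^5(X,\bbZ))$ has full rank in $\sH(W)$, and is therefore equal to it.

The double cover $W_0$ of $B=\bbP^3$ is a hypersurface in the rational fourfold $Y=\bbP(\cO_B\oplus\cO_B(3))$. In \S\ref{sub:rational}, let $Y'$ be the blow-up of $Y$ at the double points of $W_0$, so that $W'=W$. The cohomology of $Y'\times\bbP^1$ is algebraic, and in particular it vanishes in odd degrees. Lemma~\ref{lem:rational} then gives
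$$J(R)=\overline{J(W)}\simeq J(X)\,.$$

Finally, $W_0$ has rational singularities, and the direct image of $\cO_{W_0}$ on $B$ is $\cO_B\oplus\cO_B(-3)$. So $H^i(W,\cO_W)=0$ for $i>0$. Hence $H^1(W)=H^5(W)=0$, while $H^2(W)$ and $H^4(W)$ are algebraic by the Lefschetz theorems. By the blow-up formula, the cohomology of $R$ outside degree $5$ is algebraic. This completes the proof of Theorem~\ref{thm:main2}.

\end{document}
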